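\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}

\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\inner}[2]{\left\langle #1, #2 \right\rangle}

\begin{document}

\title{Finding hidden subgroups in subexponential time without solvability}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a quantum algorithm that solves the hidden subgroup and hidden shift problems in any finite group $G$ in time $\nu^{O(1)}\,2^{O(\sqrt{\log |G|})}$, where $\nu$ bounds the orders of the nonabelian composition factors of $G$. Thus Kuperberg's bound for the dihedral groups holds for all solvable groups, and for the powers $K^n$ of every fixed finite group $K$. The case $K=S_5$ answers a question of Alagic and Russell.
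\end{abstract}

\section{Introduction}

Kuperberg's sieve~\cite{Kup05} solves the hidden subgroup problem in a dihedral group $G$, and the hidden shift problem in an abelian group $G$, in quantum time
\begin{equation}\label{eq:kuperberg}
2^{O(\sqrt{\log |G|})} \, .
\end{equation}
In the \emph{hidden subgroup problem} we must find a subgroup $H \le G$, given an oracle for a function $f$ on $G$ whose level sets are the cosets $xH$. In the \emph{hidden shift problem} we must find $s \in G$, given injective functions with $f_1(x) = f_0(xs)$. In every finite group both problems can be solved with $(\log|G|)^{O(1)}$ queries~\cite{EHK04}, but that algorithm takes exponential time.

Friedl, Ivanyos, Magniez, Santha and Sen~\cite{FIMSS14} carried Kuperberg's algorithm up the derived series and obtained subexponential algorithms for all solvable groups. Their exponent exceeds that of~\eqref{eq:kuperberg} by a factor that grows with the derived length. They also gave polynomial-time algorithms for groups such as $S_4^n$; see~\cite{Gup26,Nil26} for recent progress on particular solvable families. For $S_5^n$, on the other hand, Alagic and Russell~\cite{AR17} pointed out that no nontrivial hidden shift algorithm is known. They discussed these groups as a basis for symmetric-key cryptography, and raised the following question: \emph{Can hidden shifts in $S_5^n$ be found in time $2^{O(n^\delta)}$ for some $\delta<1$?}

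The evidence in favor was a sieve of Alagic, Moore and Russell~\cite{AMR}, which finds certain subgroups of $K^n$ in time $2^{O(\sqrt{n \log n})}$. It requires a subgroup of order two, generated by an element whose nontrivial coordinates are conjugate to a known $z \in K$, and a character of $K$ with $\chi(z) = -\chi(1)$. No nonabelian simple group has such a character. Part of the difficulty is that for many $K$, including $S_5$, an algorithm that works with coset states must measure $\Omega(n)$ of them jointly~\cite{HMRRS10}.

We show that the answer is yes, with $\delta = 1/2$, and that the direct product structure is not needed. As in~\cite{FIMSS14}, we encode the input as a quantum state and make it invariant under larger and larger subgroups. The main point is that each new state costs only $16$ old ones, even when the next subgroup is $2^{\sqrt{\log|G|}}$ times as large as the last. Many further copies take part in the conversion, but they come out almost undisturbed and can be used again. This leads to two results.
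\begin{itemize}
\item If all composition factors of $G$ have order at most $\nu$, then both problems can be solved in time
\begin{equation}\label{eq:main}
\nu^{O(1)} \, 2^{O(\sqrt{\log |G|})} \, .
\end{equation}
This is Theorem~\ref{thm:small}.
\end{itemize}
For example, arbitrary hidden subgroups and hidden shifts in $A_5^n$ or $S_5^n$ can be found in time $2^{O(\sqrt n)}$. A second argument removes the dependence on the cyclic factors.
\begin{itemize}
\item The bound~\eqref{eq:main} still holds if $\nu \ge 1$ bounds only the orders of the \emph{nonabelian} composition factors. Moreover, coset states suffice in place of the oracle. See Theorem~\ref{thm:main} and Corollary~\ref{cor:mixed}.
\end{itemize}
In particular, \eqref{eq:kuperberg} holds for every solvable group with an absolute constant in the exponent. An exponent of $o(\sqrt{\log|G|})$ for this class would improve Kuperberg's bound for the dihedral groups themselves.

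Several ingredients come from earlier work. Averaging tensor powers of a state over a normal subgroup is the method of~\cite{FIMSS14}. Testing for a state by cyclically shifting it among reference copies is due to Harrow and Leung~\cite{HL11}; we use it where its error is a large negative power of the number of copies, which is what allows them to be reused. For large cyclic factors we use the connection with subset sums found by Regev~\cite{Reg04} and by Bacon, Childs and van Dam~\cite{BCD06}, together with Wagner's tree algorithm~\cite{Wag02}. The tradeoff between time and copies that results is like that of Kuperberg's collimation sieve~\cite{Kup13}. A related recent preprint on graph isomorphism~\cite{GI26} computes transporters in permutation groups by a quantum recursion along a composition series, nonabelian factors included. We make no use of its results.

Our algorithm does not contradict the hardness assumptions of~\cite{AR17}, which concern polynomial time, and it gives nothing for groups with a very large simple factor, such as $S_n$. It also leaves a wide gap between $S_4^n$ and $S_5^n$. Can hidden shifts in $S_5^n$ be found in time $2^{o(\sqrt n)}$?

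\subsection*{Notation and states that hide subgroups}

Logarithms without a subscript are to base $2$. Time counts oracle calls and one- and two-qubit gates, and we suppress factors polynomial in the lengths of the registers holding a group element or an input. We assume that elements of $G$ have unique encodings, and that we can multiply, invert, and prepare the uniform superposition over $G$. The algorithm is given a normal series of $G$ whose factors are direct powers of simple groups, such as a chief series, and a composition series refining it. Each nonabelian composition factor comes with coset representatives, and each cyclic one with its order and a generator. These data depend only on $G$. They are evident for $K^n$, and for permutation groups they can be computed within our time bounds~\cite{Ser03}.

A \emph{$G$-register} is a register carrying a unitary action of $G$ for which we can apply $\ket{g} \otimes v \mapsto \ket{g} \otimes gv$. Groups act diagonally on tensor powers, and for $M \le G$ we write
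\[
P_M = \frac{1}{|M|}\sum_{u \in M} u
\]
for the projection onto the $M$-invariant vectors. A unit vector $\psi$ \emph{hides} $H$ if $\inner{\psi}{g\psi}$ is $1$ for $g \in H$ and $0$ for $g \notin H$. Any two vectors in its orbit are then equal or orthogonal.

As in~\cite{FIMSS14}, both problems reduce to finding the subgroup hidden by a vector, given copies of that vector. One query to $f$ prepares
\begin{equation}\label{eq:graph}
\psi_f = \frac{1}{\sqrt{|G|}} \sum_{x \in G} \ket{x} \otimes \ket{f(x)} \, .
\end{equation}
If $g$ acts by $\ket{x} \mapsto \ket{xg^{-1}}$ on the first factor, then $\inner{\psi_f}{g\psi_f} = \Pr_x[f(x) = f(xg)]$, so $\psi_f$ hides $H$. For a hidden shift we have $\psi_{f_1} = s\psi_{f_0}$. Then $\psi_{f_0} \otimes \psi_{f_1}$ hides the subgroup $\{1, (s^{-1},s)\tau\}$ of $G \wr \Z_2$, where $\tau$ exchanges the two registers. This group has order $2|G|^2$ and the same nonabelian composition factors as $G$, and it inherits the required series from $G$.

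A unitary circuit $U$ \emph{takes $v$ to $w$ with error $\epsilon$} if $\norm{U(v \otimes \ket{0}) - w \otimes \ket{0}} \le \epsilon$, where $\ket{0}$ is its workspace. Errors add under composition, and $U^{-1}$ takes $w$ to $v$ with the same error. If a circuit is controlled by a register in superposition, its error is the root mean square of the errors in the branches.

The \emph{test} for an orthogonal projection $P$ is the unitary $P \otimes X + (1-P) \otimes 1$, where $X$ flips an ancilla qubit. Suppose that the average of unitaries $U_1, \dots, U_q$ acts as $P$ on a subspace which they preserve. Then the test can be performed exactly on that subspace: prepare the uniform superposition $\ket{+}$ over $\ell \in \{1,\dots,q\}$, apply $U_\ell$, flip the ancilla if the control register is still $\ket{+}$, and undo the first two operations. Indeed, a vector in the image of $P$ is fixed by every $U_\ell$, while a vector in its kernel leaves the control register orthogonal to $\ket{+}$.

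Finally, we need fixed-point amplitude amplification. The rotation angles in this circuit can be computed in polynomial time~\cite{Haa19}.

\begin{fact}[{\cite[Theorem 27]{GSLW19}}]\label{fact:aa}
For $0 < \delta, \epsilon \le 1/2$ there is a circuit which takes $v$ to $Pv/\norm{Pv}$ with error $\epsilon$, for every unit vector $v$ and orthogonal projection $P$ with $\norm{Pv} \ge \delta$. It has $O(\delta^{-1}\log(1/\epsilon))$ gates, each of which is a test for $P$, a test for the projection onto $v$, or a fixed gate on the ancilla.
\end{fact}

\section{Remarks on normal series and invariant states}\label{sec:series}

We first describe the states that the algorithm will prepare. Let $\nu \ge 1$ bound the orders of the nonabelian composition factors of $G$, and let $R$ be the least power of two with
\begin{equation}\label{eq:R}
R \ge \nu \qquad\text{and}\qquad \log R \ge 4\sqrt{\log|G|} + L_0 \, ,
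\end{equation}
where $L_0 \ge 8$ is a sufficiently large absolute constant. Our goal is time $R^{O(1)}$. All implied constants below are absolute and, in bounds expressed in terms of $R$, independent of $L_0$.

\begin{lemma}\label{lem:series}
There is a series $1 = G_0 < \dots < G_m = G$, with a subseries $1 = N_0 < \dots < N_r = G$, such that
\begin{enumerate}
\item each $N_j$ is normal in $G$, and each $G_i$ with $N_{j-1} \le G_i \le N_j$ is normal in $N_j$;
\item each index $q_i = [G_i : G_{i-1}]$ is either at most $R^5$ or prime; and
\item $m \le 1 + \log_R |G|$.
\end{enumerate}
\end{lemma}

\begin{proof}
To \emph{thin} a series, repeatedly delete a term whose lower neighbor has index at most $R^5$ in its upper neighbor. When this is no longer possible, the orders of any two consecutive factors have product greater than $R^5$. So a thinned series of a group $V$ has at most $1 + \frac25 \log_R|V|$ factors, each of which is an original factor or has order at most $R^5$.

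Obtain the $N_j$ by thinning the given normal series. If $|N_j/N_{j-1}| > R^5$, this factor is a direct power of a simple group, and all its subnormal subgroups are normal. In that case insert the part of the composition series between $N_{j-1}$ and $N_j$, and thin that part. A remaining factor of order greater than $R^5$ is simple, and has prime order because $\nu \le R$. Lastly, $m \le r + \frac25\log_R|G| \le 1 + \frac45 \log_R|G|$.
\end{proof}

We call the passage from $G_{i-1}$ to $G_i$ \emph{step} $i$, and the steps between $N_{j-1}$ and $N_j$ form \emph{layer} $j$. Step $i$ is \emph{small} if $q_i \le R^5$, and \emph{large} otherwise. Its \emph{arity} is
\[
b_i = \begin{cases} 16 & \text{if step $i$ is small,} \\ 2^d & \text{if step $i$ is large and $R^{d+1} \le q_i < R^{d+2}$.} \end{cases}
\]
In the second case $d \ge 4$. Let $\beta_j$ be the product of the arities in layer $j$, and let $\beta = \prod_j \beta_j$. Since $\log_R|G| \le \frac14\sqrt{\log|G|}$, we have
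\begin{equation}\label{eq:beta}
\log \beta \le 4m + \log_R|G| \le 4 + 5\log_R|G| \le \tfrac12 \log R \, .
\end{equation}

A unit vector $\phi$ in a $G_i$-register is \emph{admissible} for step $i$ if it hides a subgroup of $G_i$ containing $G_{i-1}$. For such a vector,
\begin{equation}\label{eq:weight}
\norm{P_{G_i}\phi^{\otimes b_i}}^2 = \Exp_{u \in G_i} \inner{\phi}{u\phi}^{b_i} \ge \frac{1}{q_i} \, ,
\qquad\text{and we set}\qquad
\phi^+ = \frac{P_{G_i}\phi^{\otimes b_i}}{\norm{P_{G_i}\phi^{\otimes b_i}}} \, .
\end{equation}

Now let $\psi$ hide $H \le G$. We define a vector $\Psi_j$ for each layer, starting from $\Psi_0 = \psi$, and a vector $\phi_i(x)$ for each step $i$ and each $x \in G$. If layer $j$ consists of the steps $a, \dots, k$, put
\[
\phi_a(x) = x\Psi_{j-1} \, , \qquad \phi_{i+1}(x) = \phi_i(x)^+ \quad (a \le i < k) \, , \qquad
\Psi_j = \frac{1}{\sqrt{|G|}} \sum_{x \in G} \ket{x} \otimes \phi_k(x)^+ \, .
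\]
On $\Psi_j$ the group acts through the first factor only, as in~\eqref{eq:graph}. This factor is there because the subgroups inside a layer need not be normal in $G$.

\begin{lemma}\label{lem:states}
Each $\Psi_j$ hides $N_jH$. If step $i$ lies in layer $j$, then for all $x, y \in G$ and $u \in N_j$,
\begin{equation}\label{eq:labels}
u\phi_i(x) = \phi_i(ux) \qquad\text{and}\qquad
\inner{\phi_i(x)}{\phi_i(y)} = \begin{cases} 1 & \text{if $y \in G_{i-1}xH$,} \\ 0 & \text{otherwise.}\end{cases}
\end{equation}
In particular, $\phi_i(x)$ is admissible for step $i$.
\end{lemma}

\begin{proof}
Suppose that $\Psi_{j-1}$ hides $N_{j-1}H$. Then~\eqref{eq:labels} holds for the first step of layer $j$, because $xN_{j-1}H = N_{j-1}xH$. Assuming~\eqref{eq:labels} for step $i$, we claim that it holds for the vectors $\phi_i(x)^+$ with $G_i$ in place of $G_{i-1}$. The first identity holds because $G_i$ is normal in $N_j$, so that $P_{G_i}$ commutes with $u$. For the second, note that
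\[
\inner{P_{G_i}\phi_i(x)^{\otimes b_i}}{P_{G_i}\phi_i(y)^{\otimes b_i}} = \Pr_{u \in G_i}[\,uy \in G_{i-1}xH\,] \, ,
\]
which vanishes if $y \notin G_ixH$. If instead $y \in uxH$ with $u \in G_i$, then $\phi_i(y) = u\phi_i(x)$ and the two projections are equal. This proves the claim, and by induction~\eqref{eq:labels} holds throughout the layer. For its last step $k$, the claim gives
\[
\inner{\Psi_j}{g\Psi_j} = \Exp_{x} \inner{\phi_k(x)^+}{\phi_k(xg)^+} = \Pr_x[\,xg \in N_jxH\,] \, .
\]
As $N_j$ is normal in $G$, this is $1$ if $g \in N_jH$ and $0$ otherwise.
\end{proof}

\section{An algorithm for small composition factors}\label{sec:small}

\begin{theorem}\label{thm:small}
Let $G$ be a finite group whose composition factors all have order at most $\nu$. Given copies of a vector that hides a subgroup $H \le G$, a quantum algorithm finds generators for $H$ with probability at least $9/10$ in time $\nu^{O(1)}\,2^{O(\sqrt{\log|G|})}$.
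\end{theorem}

We could prepare $\phi^+$ by measuring $P_{G_i}$, but this may succeed with probability only $1/q_i$, and over all the steps we would lose a factor of $|G|$. We therefore ask for a circuit that wastes no copies. Writing $b = b_i$, a \emph{converter} for step $i$ is a circuit of size $R^{O(1)}$ which, for every admissible $\phi$, takes
\[
\phi^{\otimes b} \otimes \chi \quad\text{to}\quad \phi^+ \otimes \chi \, , \qquad\text{where } \chi = \phi^{\otimes b(R-1)} \, ,
\]
with error $O(R^{-5})$. Here controlled group elements and controlled swaps of registers count as gates. We call $\chi$ the \emph{catalyst}. We picture the $bR$ registers as an array with $b$ rows and $R$ columns, of which the first column is converted.

\begin{lemma}\label{lem:small}
Every small step has a converter.
\end{lemma}

\begin{proof}
Apply Fact~\ref{fact:aa} with $v = \phi^{\otimes 16}$, $P = P_{G_i}$, $\epsilon = R^{-5}$ and $\delta = R^{-5/2}$, as~\eqref{eq:weight} permits. The resulting ideal circuit makes $O(R^3)$ tests, and it keeps the first column in the subspace
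\[
\cW = \operatorname{span}\{ (u\phi)^{\otimes 16} : u \in G_i \} \, .
\]
Since $G_{i-1}$ is normal in $G_i$ and fixes $\phi$, it acts trivially on $\cW$. Hence $P$ is the average of $q_i \le R^5$ coset representatives on $\cW$, and its test can be performed exactly.

It remains to test for $v$. Let $\Z_R^{16}$ act on the array by shifting each row cyclically, and let $Q$ be the average of this action. We use the test for $Q$ in place of the test for $v$. Clearly $Q$ fixes $v \otimes \chi$. Every $u\phi$ is equal or orthogonal to $\phi$, so any $w \in \cW$ orthogonal to $v$ lies in $(\phi^\perp)^{\otimes 16}$. A nonzero shift moves a copy of $\phi$ into the first position of some row, and thus sends $w \otimes \chi$ to a vector orthogonal to it. Therefore
\[
\norm{Q(w \otimes \chi)}^2 = \inner{w \otimes \chi}{Q(w \otimes \chi)} = R^{-16}\norm{w}^2 \, .
\]
So on every state reached by the ideal circuit, the outputs of the two tests differ by at most $2R^{-8}$. Replacing the tests one at a time, we get a total error of $R^{-5} + O(R^3 \cdot R^{-8}) = O(R^{-5})$.
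\end{proof}

The next lemma, which allows large steps as well, shows that this error is small enough for all the conversions we need.

\begin{lemma}\label{lem:assemble}
Suppose that every step has a converter. Then for any step $i$ and any $x \in G$, we can prepare $\phi_i(x)^{\otimes R^2}$ to within trace distance $O(1/R)$ from $R^3$ copies of $\psi$, in time $R^{O(1)}$.
\end{lemma}

\begin{proof}
Consider layer $j$, with steps $a, \dots, k$. Write $B_\ell = b_a \cdots b_\ell$ and $B = B_k = \beta_j$. Fix $x \in G$ for now, and call copies of $x\Psi_{j-1}$ \emph{raw}. Once the catalysts for steps $a, \dots, \ell$ are in place, a tree of fewer than $B_\ell$ conversions turns $B_\ell$ raw copies into one copy of $\phi_\ell(x)^+$ and returns those catalysts. The catalyst for step $a$ consists of raw copies, so we can build all the catalysts in order. This takes $(R-1)\sum_\ell B_\ell \le 2RB$ raw copies and at most $2RB$ conversions.

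Now make one copy of $\phi_k(x)^+$ from $B$ more raw copies, and then run the circuit that built the catalysts backwards. With at most $5RB$ conversions, we have taken
\[
(x\Psi_{j-1})^{\otimes (B + 2RB)} \quad\text{to}\quad \phi_k(x)^+ \otimes (x\Psi_{j-1})^{\otimes 2RB} \, .
\]
This circuit does not depend on $x$. So we may prepare $x$ in uniform superposition, apply $x$ to $B + 2RB$ copies of $\Psi_{j-1}$, run the circuit, and apply $x^{-1}$ to the last $2RB$ registers. This takes
\[
\Psi_{j-1}^{\otimes (B + 2RB)} \quad\text{to}\quad \Psi_j \otimes \Psi_{j-1}^{\otimes 2RB} \, .
\]
By reusing the last $2RB$ registers, we can make any number $T \ge 2R$ of copies of $\Psi_j$ from $BT + 2RB \le B^2T$ copies of $\Psi_{j-1}$.

Let $T_r = R^2$ and $T_{j-1} = \beta_j^2T_j$. By~\eqref{eq:beta}, $T_0 = \beta^2R^2 \le R^3$. In each layer $j$ below the one containing step $i$, make $T_j$ copies of $\Psi_j$ from $T_{j-1}$ copies of $\Psi_{j-1}$. In the layer containing step $i$, use the given $x$ and only the steps before $i$ to make $R^2$ copies of $\phi_i(x)$. The number of conversions is at most
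\[
\sum_{j=1}^r 5R\beta_jT_j \le 5R\sum_{j=1}^r T_{j-1} \le 10R^4 \, ,
\]
so the total error is $O(1/R)$. Each register handled by a converter consists of at most $\beta$ input registers and at most $\beta$ registers holding a group element. The time is therefore $R^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Since $R \ge \nu$, every step is small, so Lemmas~\ref{lem:small} and~\ref{lem:assemble} apply. For each step $i$ we can carry out two tasks.
\begin{enumerate}
\item[(a)] Given $g \in G$, decide whether $g \in G_{i-1}H$.
\item[(b)] Given $g \in G_iH$, find $u \in G_i$ with $ug \in G_{i-1}H$.
\end{enumerate}
For (a), apply the swap test to $\phi_i(g)$ and $\phi_i(1)$. By Lemma~\ref{lem:states} it accepts with probability $1$ if $g \in G_{i-1}H$ and $1/2$ otherwise, up to $O(1/R)$. With $R$ independent repetitions we err with probability $\e^{-\Omega(R)}$. For (b), apply (a) to $ug$ for each coset representative $u$ of $G_{i-1}$ in $G_i$.

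Given $g \in G_\ell H$, performing (b) for $i = \ell, \ell-1, \dots, 1$ produces an element of $H \cap G_\ell\, g$. Now for each $i$ and each coset representative $g$ of $G_{i-1}$ in $G_i$, decide whether $g \in G_{i-1}H$. If so, output an element of $H \cap G_{i-1}g$. The elements output for step $i$ lie in $H \cap G_i$ and generate it modulo $H \cap G_{i-1}$. By induction on $i$, the whole output generates $H$.

We perform task (a) at most $R^{O(1)}$ times. The total time is $R^{O(1)}$, and the probability of any error is $R^{O(1)}\e^{-\Omega(R)} \le 1/10$.
\end{proof}

\section{The case of large cyclic factors}\label{sec:large}

We turn to a large step $i$. Write $p = q_i$ and $b = b_i = 2^d$, so that $p$ is prime and
\[
R^{d+1} \le p < R^{d+2} \, , \qquad d \ge 4 \, , \qquad b \le R \, .
\]
We can afford neither $\sqrt p$ rounds of amplification nor a search through $p$ cosets. Instead we will give each register of the array a Fourier label in $\Z_p$, and select one register from each row so that the selected labels have a prescribed sum.

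Fix $t \in \{0, \dots, p-1\}$, and let $y$ be a uniformly random $b \times R$ array with entries in $\{0, \dots, p-1\}$. For $J \in \{1, \dots, R\}^b$, let $\Sigma(J)$ be the integer $\sum_k y_{k,J_k}$. Define
\[
S = \{ J : \Sigma(J) \equiv t \bmod p \} \, , \qquad \mu = \frac{R^b}{p} \, , \qquad
\sigma = \sigma(y,t) = \frac{1}{\sqrt\mu}\sum_{J \in S}\ket{J} \, .
\]
We wish to prepare $\sigma$. Wagner's algorithm finds only solutions of a special form, so we will partition $S$ into classes, each of which a version of that algorithm can list.

\paragraph{The number of solutions}
For $J \ne J'$, each of $\Sigma(J)$ and $\Sigma(J')$ involves an entry that the other does not. So these sums are uniform and pairwise independent modulo $p$, whence $\Exp|S| = \mu$ and $\Var|S| \le \mu$. Since $\mu > R^{2^d-d-2} \ge R^{10}$,
\begin{equation}\label{eq:norm}
\Exp_y \bigl(1 - \norm{\sigma}\bigr)^2 \le \Exp_y \bigl(1 - \norm{\sigma}^2\bigr)^2 \le \frac1\mu \le R^{-10} \, .
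\end{equation}

\paragraph{Signatures}
Identify the rows with the leaves of a complete binary tree of height $d$. Let $h(v)$ be the height of a node $v$, and let $\Sigma_v(J)$ be the part of $\Sigma(J)$ coming from the rows below $v$. A \emph{signature} consists of an integer $w \in \{0, \dots, b-1\}$ and a residue $z_v$ modulo $R^{h(v)}$ for each node $v$, such that
\[
z_{\mathrm{root}} \equiv t + wp \pmod{R^d} \qquad\text{and}\qquad z_{v'} + z_{v''} \equiv z_v \pmod{R^{h(v)-1}}
\]
whenever $v$ has children $v'$ and $v''$. A signature is specified by choosing $w$ and the residues at the left children freely. As $\sum_{h=1}^d 2^{d-h}(h-1) = b-d-1$, there are exactly $bR^{b-d-1}$ signatures. Each $J \in S$ has a signature, given by $\Sigma(J) = t+wp$ and $z_v \equiv \Sigma_v(J)$.

Given a signature, let $\cL_v$ be the list of all choices $J'$ of one entry in each row below $v$ such that $\Sigma_u(J') \equiv z_u \pmod{R^{h(u)}}$ for every node $u$ in the subtree rooted at $v$. Call the signature \emph{light} if $|\cL_v| \le R^{12}$ for all $v$. Each list is obtained by examining all pairs from the lists of the two children. So in time $R^{O(1)}$ we can decide whether a signature is light and, if it is, write down in lexicographic order all the solutions that have it. Let $S'$ be the set of solutions with light signatures, and let $\sigma' = \mu^{-1/2}\sum_{J \in S'}\ket{J}$.

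\paragraph{The lengths of the lists}
Fix $J$, and condition on values of the entries $y_{k,J_k}$ for which $J \in S$. This fixes the signature of $J$, while the other entries remain independent and uniform. A choice $J'$ belongs to $\cL_v$ exactly when, for every $u$ in the subtree rooted at $v$, the differences $y_{k,J'_k} - y_{k,J_k}$ in the rows below $u$ sum to $0$ modulo $R^{h(u)}$.

Suppose first that the other entries were exactly uniform modulo $R^d$, and let $E_h$ be the expected length of a list at height $h$. We claim that if $J'$ differs from $J$ below $v$, then conditioned on $J' \in \cL_v$, its sum of differences is uniform on the multiples of $R^{h(v)}$ modulo $R^d$. This is clear at a leaf. At a node $v$ of height $h \ge 1$, condition on both halves of $J'$ belonging to the lists of the children. The halves are independent and at least one differs from $J$, so the sum is uniform on the multiples of $R^{h-1}$. Thus $J'$ enters $\cL_v$ with probability $1/R$, and the claim follows. Since the lists of the two children are independent, and the restriction of $J$ is always present,
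\[
E_0 = R \, , \qquad E_h = 1 + \frac{E_{h-1}^2 - 1}{R} \, .
\]
By induction, $E_h \le R(1+1/R)^{2^h-1} \le \e R$.

In truth, an entry takes each residue modulo $R^d$ with probability at most $R^{-d} + 1/p \le (1+1/R)R^{-d}$. The event $J' \in \cL_v$ involves at most $b$ random entries, so its probability is larger by a factor of at most $(1+1/R)^b \le \e$. Hence $\Exp|\cL_v| \le \e^2R$. By Markov's inequality and a union bound over the fewer than $2R$ nodes, the signature of $J$ fails to be light with probability at most $2\e^2R^{-10}$. Summing over $J$ gives
\begin{equation}\label{eq:light}
\Exp_y \norm{\sigma - \sigma'}^2 = \frac{\Exp|S \setminus S'|}{\mu} \le 2\e^2R^{-10} \, .
\end{equation}

\begin{lemma}\label{lem:sample}
There is a circuit of size $R^{O(1)}$, controlled by $y$ and $t$, that prepares a unit vector $\tilde\sigma(y,t)$ such that, for every $t$,
\[
\Exp_y \norm{\tilde\sigma(y,t) - \sigma(y,t) \otimes \ket{0}}^2 = O(R^{-10}) \, .
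\]
When $y = 0$ and $t = 0$, it prepares exactly the uniform superposition over all $J$.
\end{lemma}

\begin{proof}
Consider pairs consisting of a signature and an integer $\ell \in \{1, \dots, R^{12}\}$. Call a pair \emph{valid} if the signature is light and belongs to at least $\ell$ solutions. Taking the $\ell$th solution is a bijection from the valid pairs to $S'$. Validity, the bijection and its inverse can all be computed in time $R^{O(1)}$. If $\norm{\sigma'} \ge 1/2$, the fraction of pairs that are valid is at least
\[
\frac{\mu/4}{bR^{b-d-1}R^{12}} = \frac{R^{d+1}}{4pbR^{12}} \ge \frac{R^{-14}}{4} \, .
\]
Prepare the uniform superposition over all pairs, and apply Fact~\ref{fact:aa} to the projection onto the valid ones, with $\delta = R^{-7}/2$ and $\epsilon = R^{-5}$. Then compute the solution from the pair, and use it to erase the pair.

We omit the workspace from the notation. If $\norm{\sigma'} \ge 1/2$, the result $\tilde\sigma$ is within $R^{-5}$ of $\sigma'/\norm{\sigma'}$. Otherwise $\norm{\tilde\sigma - \sigma'} \le 1 + \norm{\sigma'} \le 3(1 - \norm{\sigma'})$. In either case,
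\[
\norm{\tilde\sigma - \sigma} \le R^{-5} + 3\bigl|1 - \norm{\sigma'}\bigr| + \norm{\sigma - \sigma'}
\le R^{-5} + 3\bigl|1 - \norm{\sigma}\bigr| + 4\norm{\sigma - \sigma'} \, ,
\]
and the bound follows from~\eqref{eq:norm} and~\eqref{eq:light}. When $y = 0$ and $t = 0$ we prepare the uniform superposition instead. It is the unit vector closest to $\sigma$, so the error does not increase.
\end{proof}

We can now state the general result.

\begin{theorem}\label{thm:main}
Let $G$ be a finite group whose nonabelian composition factors have order at most $\nu$, where $\nu \ge 1$. Given copies of a vector that hides a subgroup $H \le G$, a quantum algorithm finds generators for $H$ with probability at least $9/10$ in time
\[
\nu^{O(1)}\,2^{O(\sqrt{\log|G|})} \, .
\]
The same bound holds for the hidden subgroup and hidden shift problems in $G$.
\end{theorem}

\begin{proof}
We supply a converter and a method for task (b) for each large step $i$. Let $c$ generate $G_i$ modulo $G_{i-1}$, and let $\omega = \e^{2\pi\sqrt{-1}/p}$. If $\phi$ is admissible, then $G_{i-1}$ acts trivially on the span of its orbit, so the eigenvalues of $c$ there are powers $\omega^z$. Phase estimation with the Fourier transform over $\Z_p$ computes the \emph{label} $z$ exactly~\cite{MZ04}. Let $\Pi_t$ be the projection onto the $\omega^t$-eigenspace of $c$ acting on $b$ registers. Define a circuit $W_t$ on the $b \times R$ array as follows.
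\begin{enumerate}
\item Compute the array $y$ of labels.
\item Run the circuit of Lemma~\ref{lem:sample} to prepare a register $J$, and then uncompute $y$.
\item In each row $k$, swap the registers in positions $1$ and $J_k$.
\item Apply Hadamard gates to the register $J$.
\end{enumerate}

As $p$ is prime, $\phi$ hides either $G_i$ or $G_{i-1}$. In the first case $y = 0$ and $\phi^+ = \phi^{\otimes b}$, and $W_0$ returns its input exactly. In the second case $\phi = p^{-1/2}\sum_z e_z$, where $e_z$ is a unit vector with label $z$. So $\phi^{\otimes bR} = p^{-bR/2}\sum_y e_y$, where $e_y$ is the tensor product of the $e_z$ prescribed by $y$. By Lemma~\ref{lem:sample}, the state after the second operation is within $O(R^{-5})$ of
\[
p^{-bR/2}\sum_y e_y \otimes \sigma(y,t) = \frac{1}{\sqrt\mu}\sum_J \bigl(\Pi_t^J\phi^{\otimes bR}\bigr) \otimes \ket{J} \, ,
\]
where $\Pi_t^J$ is $\Pi_t$ applied to the registers selected by $J$, and the sum is over all $J$. The swaps turn $\Pi_t^J\phi^{\otimes bR}$ into $(\Pi_t\phi^{\otimes b}) \otimes \chi$, which does not depend on $J$. The Hadamard gates then turn $\mu^{-1/2}\sum_J\ket{J}$ into $\sqrt p\,\ket{0}$. Thus, with error $O(R^{-5})$,
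\begin{equation}\label{eq:W}
W_t \quad\text{takes}\quad \phi^{\otimes b} \otimes \chi \quad\text{to}\quad \bigl(\sqrt p\;\Pi_t\phi^{\otimes b}\bigr) \otimes \chi \, .
\end{equation}
Since $\sqrt p\,\Pi_0\phi^{\otimes b} = \phi^+$, the circuit $W_0$ is a converter. Hence Lemma~\ref{lem:assemble} applies, and task (a) can be carried out as before at every step.

For task (b), let $g \in G_iH$. If $g \in G_{i-1}H$, which we check with (a), return $u = 1$. Otherwise let $\phi = \phi_i(1)$. By Lemma~\ref{lem:states} we have $\phi_i(g) = c^a\phi \ne \phi$ for some $a$, so $\phi$ hides $G_{i-1}$, and $u = c^{-a}$ is a correct answer. To find $a$, use Lemma~\ref{lem:assemble} twice to prepare
\[
(c^a\phi)^{\otimes b} \otimes \chi = \frac{1}{\sqrt p}\sum_{t} \omega^{at}\,\bigl(\sqrt p\;\Pi_t\phi^{\otimes b}\bigr) \otimes \chi \, .
\]
Compute the total label $t$ of the first column in a new register, and apply $W_t^{-1}$. By~\eqref{eq:W}, the result is within $O(R^{-5})$ of
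\[
\phi^{\otimes bR} \otimes \frac{1}{\sqrt p}\sum_t \omega^{at}\ket{t} \, .
\]
Allowing for the error of Lemma~\ref{lem:assemble}, an inverse Fourier transform gives $a$ with probability $1 - O(1/R)$. The majority of $R$ independent runs is wrong with probability $\e^{-\Omega(R)}$.

Now find $H$ as in the proof of Theorem~\ref{thm:small}, except that at a large step we examine only the representative $g = c$. This suffices because the image of $H \cap G_i$ in $G_i/G_{i-1}$ is trivial or everything. The time is again $R^{O(1)}$. The last statement of the theorem follows from the reductions given after~\eqref{eq:graph}.
\end{proof}

The input need not be pure, and its orbit need not be orthogonal. The following form of the theorem covers the state hidden subgroup problem of~\cite{BGW25}, from which we borrow the use of tensor powers. With $\gamma = 1$ it covers the usual coset state, which is the state of the first register in~\eqref{eq:graph}.

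\begin{corollary}\label{cor:mixed}
Let $G$ and $\nu$ be as in Theorem~\ref{thm:main}, let $H \le G$, and let $0 < \gamma \le 1$. Let $\rho$ be a density matrix on a $G$-register with $\tr(g\rho) = 1$ for $g \in H$ and $|\tr(g\rho)| \le 1-\gamma$ for $g \notin H$. Then $H$ can be found from copies of $\rho$, with probability at least $2/3$, in time $(\nu/\gamma)^{O(1)}\,2^{O(\sqrt{\log|G|})}$.
\end{corollary}

\begin{proof}
Tang, Wright and Zhandry~\cite{TWZ25} give a channel that turns $\ell$ copies of $\rho$ into $\ell$ copies of a single random purification $\xi$ of $\rho$. It can be implemented to any constant accuracy in time polynomial in $\ell$ and the number of qubits of $\rho$. Since $\inner{\xi}{g\xi} = \tr(g\rho)$ for every purification, we may assume that we have copies of a fixed $\xi$.

Let $T$ be the number of copies used in Theorem~\ref{thm:main}, and choose $k = O(\gamma^{-1}\log(T|G|))$ so that $\eta = |G|(1-\gamma)^k \le 1/(10T)$. The linear map $A$ on $\C[G/H]$ given by $A\ket{gH} = (g\xi)^{\otimes k}$ commutes with $G$ and satisfies $\norm{A^*A - 1} \le \eta$. So $A(A^*A)^{-1/2}$ is an isometry that commutes with $G$ and lies within $\eta$ of $A$. It sends $\ket{H}$ to a vector $\psi$ that hides $H$ and lies within $\eta$ of $\xi^{\otimes k}$. Running the algorithm on $\xi^{\otimes k}$ in place of $\psi$ lowers its probability of success by at most $T\eta \le 1/10$.
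\end{proof}

\end{document}
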